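\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\numberwithin{equation}{section}

\title{Small-time global exact controllability of nonlinear
Schr\"odinger equations on tori with one bilinear control}
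\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Schr\"odinger equation on $\T^d$ with a smooth real
potential $V$ and nonlinearity $\kappa|\psi|^{2p}\psi$. In every
dimension, we construct one continuous control potential with which any
two states of unit mass in $H^s$, $s>d/2$, can be joined exactly, in any
positive time, for all $V$, $p$, and $\kappa$. The scalar control is
integrable, and it is square integrable if $s>d$. The proof replaces the
linear test by an iteration of second-order transitions through very high
Fourier modes.

On the circle, we also show that three explicit potentials give global
exact controllability with trajectories in $H^2$, again for all $V$, $p$,
and $\kappa$. Nersesyan obtained this with five potentials, for $V=0$ and
under a lower bound on $\kappa$.
\end{abstract}

\noindent\textbf{2020 Mathematics Subject Classification:}
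93B05, 35Q55, 93C20, 81Q93.

\noindent\textbf{Keywords:} Nonlinear Schr\"odinger equation, scalar
bilinear control, exact controllability, averaging, random Fourier series.

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

This paper deals with the exact controllability of the equation
\begin{equation}\label{E:nls}
i\partial_t\psi=-\Delta\psi+V(x)\psi+\kappa|\psi|^{2p}\psi
+(u(t)\cdot Q(x))\psi
\end{equation}
on $\T^d=\R^d/2\pi\Z^d$. Throughout, $d,p\ge1$ are integers,
$\kappa\in\R$, and $V\in C^\infty(\T^d;\R)$. The control potentials
$Q=(Q_1,\dots,Q_q)$ are bounded and real, and the control $u$ takes values
in $\R^q$. A solution is a bounded function satisfying Duhamel's formula
in $L^2$. It is determined by $u$ and its initial state, and its $L^2$
norm is constant. We give $\T^d$ total measure one, which amounts to
rescaling $\kappa$, and write $\bS$ for the unit sphere of $L^2(\T^d;\C)$.

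Nersesyan \cite[Theorem~B]{N} proved that \eqref{E:nls} is exactly
controllable on $H^2\cap\bS$ in any positive time when $d=1$, $V=0$, and
$\kappa$ lies above an explicit negative threshold. He uses $q=5$
potentials. We show that states can be joined exactly with $q=1$, in every
dimension, and with no condition on $V$ or $\kappa$.

\subsection*{Global exact controllability with one control}

\begin{main}\label{T:A}
For every $d\ge1$, there is $Q\in C(\T^d;\R)$ such that the following
holds for all $V$, $p$, and $\kappa$. For any $s>d/2$, $T>0$, and
$\psi_0,\psi_1\in H^s\cap\bS$, there are a control $u\in L^1(0,T;\R)$ and
a solution $\psi\in C([0,T]\times\T^d)$ of \eqref{E:nls} such that
$$
\psi(0)=\psi_0,\qquad\psi(T)=\psi_1.
$$
If $s>d$, the control can be chosen in $L^2(0,T;\R)$.
\end{main}

The number of controls is the smallest possible. The range $s>d/2$ is the
whole range for bounded solutions, because $H^{d/2}$ contains unbounded
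functions. The potential cannot belong to $H^r$ with $r>d/2$, since a
solution issued from a constant would then stay in $H^r$. Nevertheless,
with our potential the equation is locally well posed, for all integrable
controls, in a Banach algebra that contains every $H^s$ with $s>d/2$.

For $d=1$ and $s=2$, Theorem~\ref{T:A} joins the states considered in
\cite{N} by one $L^2$ control. Let us also say what it does not give. We do
not know whether $L^2$ controls suffice for $d/2<s\le d$. The potential
involves signs chosen by a probabilistic argument, and we do not claim
that the trajectory stays in $H^s$.

\subsection*{Global exact controllability in $H^2$ on the circle}

With three controls, we obtain explicit potentials and trajectories in
$H^2$. As in \cite{N}, let
$$
Q_c(x)=\sum_{n\ge1}\frac{\cos nx}{n^2},\qquad
Q_s(x)=\sum_{n\ge1}\frac{\sin nx}{n^2}.
$$

\begin{main}\label{T:B}
Let $d=1$ and $Q=(\cos x,\ \sin x,\ Q_c(x)+Q_s(x-\pi))$. For all $V$, $p$,
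and $\kappa$, any $T>0$, and any $\psi_0,\psi_1\in H^2\cap\bS$, there are
a control $u\in L^2(0,T;\R^3)$ and a solution $\psi\in C([0,T];H^2)$ of
\eqref{E:nls} with $\psi(0)=\psi_0$ and $\psi(T)=\psi_1$. The same holds,
with four controls, for $Q=(\cos x,\sin x,P_c,P_s)$, where $(P_c,P_s)$ is
any admissible pair in the sense of \cite[Definition~4.1]{N}.
\end{main}

By the last assertion, \cite[Theorem~B]{N} holds without its hypotheses on
$V$ and $\kappa$. This includes the resonant values of $\kappa$ left open
in \cite[Remark~4.7]{N}.

\subsection*{Previous work}

For bounded control operators, the reachable set of a linear equation with
bilinear control lies in a countable union of compact sets
\cite{BMS,BCC}. This is compatible with Theorem~\ref{T:A}, since $H^s$ is
such a union in $L^2$. In one dimension, local exact controllability is
usually obtained from a moment problem, following Beauchard and Laurent
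\cite{BL}. Besides \cite{N}, the closest result to ours is that of Buffe,
Duca, and Robert \cite{BDR}. For $d=1$ and $V=0$, they join nowhere
vanishing states of winding number zero in $H^s$, $s>1/2$, in any time.
They use five $L^2$ controls, or seven for resonant $\kappa$.

In higher dimensions, the moment method meets the lack of a spectral gap.
Nersesyan and Nersisyan \cite{NN} obtained exact controllability of the
linear equation on rectangles in infinite time. Approximate
controllability in small time on $\T^d$, with several smooth potentials,
was developed in \cite{DN,BP,N2}. We know of no earlier exact
controllability result in finite time for \eqref{E:nls} with $d\ge2$, even
for $\kappa=0$.

Several of our tools are borrowed. Transitions through an auxiliary level
are the Raman transitions of atomic physics, and their use to produce
reflections appears in \cite{IKV}. For resonant averaging, see \cite{Ch}
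and, in the Wiener algebra, \cite{CDS}. Quadratic terms were shown to
restore small-time local controllability of some scalar-input equations in
\cite{BM,BMP}. Treating more and more modes on shrinking time intervals
goes back to \cite{LR}. The use of an irregular reference control in
Section~\ref{S:5} follows \cite{KNS}.

\subsection*{Outline of the proofs}

The potential in Theorem~\ref{T:A} is a sum of wave packets with rapidly
increasing carrier frequencies $N_j$. Near $N_j$, the numbers $|N_j+n|^2$
are far apart. Hence one scalar control can act separately on each mode
$N_j+n$, at a cost independent of the size of $N_j$. By filling these
modes and emptying them again, we act at second order on the low modes.
Large pulses give approximate controllability. Small pulses reduce the
distance to a smooth reference solution, and infinitely many of them, of
summable cost, remove it.

Two difficulties arise. First, each pulse leaves errors at high
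frequencies, which must be corrected later. We show that they concentrate
on sets $S_j$ of small cardinality. Second, to reach all $s>d/2$, the
Fourier coefficients of the $j$th packet must be almost as large as
$|S_j|^{-1/2}$, and are then not summable. We give them random signs and
show that the resulting functions generate an algebra of continuous
functions invariant under the free flow.

For Theorem~\ref{T:B}, we linearize along a trajectory whose control has a
dense set of jumps. A moment problem at high frequencies shows that the
linearized endpoint map has closed range, and the jumps force this range
to be dense.

Section~\ref{S:1} contains two elementary estimates. The potential is
constructed in Section~\ref{S:2}. Sections~\ref{S:3} and~\ref{S:4} prove
Theorem~\ref{T:A}, and Section~\ref{S:5} proves Theorem~\ref{T:B}. The
signs are chosen in the Appendix.

\section{Preliminaries}\label{S:1}

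We write $\|\cdot\|$ and $\lan f,g\ran=\int f\bar g$ for the norm and
scalar product of $L^2$. Let $e_n=e^{in\cdot x}$,
$\lan n\ran=(1+|n|^2)^{1/2}$, and $U(t)=e^{it\Delta}$. The spectrum of $f$
is the support of $\hat f$. The Wiener algebra $W$ has norm
$\|f\|_W=\sum|\hat f(n)|$. We set $F(\psi)=V\psi+\kappa|\psi|^{2p}\psi$, so
that
\begin{equation}\label{E:lin}
F'(\phi)v=Av+A'\bar v,\qquad A=V+(p+1)\kappa|\phi|^{2p},\qquad
A'=p\kappa|\phi|^{2p-2}\phi^2.
\end{equation}
If $\psi$ is a solution with control $u$, then $\overline{\psi(T-t)}$ is a
solution with control $u(T-t)$. Until Section~\ref{S:5}, we take $q=1$.

An \emph{invariant algebra} is a Banach algebra $\cA\subset C(\T^d)$ whose
norm dominates the uniform norm, on which conjugation is an isometry and
$U(t)$ is a strongly continuous group of isometries. If $V,Q\in\cA$, the
contraction principle gives local solutions in $\cA$ for $u\in L^1$, and
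they continue as long as their norm stays bounded. Below, $I$ is a compact
interval with left endpoint $t_0$.

\begin{lemma}\label{L:exist}
There is $c_0=c_0(p,\kappa)\in(0,1)$ with the following property. Let
$\cA$ be an invariant algebra, $M\ge1$,
$\|\psi(t_0)\|_\cA,\|V\|_\cA\le2M$, and $\|Q\|_\cA\le2$. If
\begin{equation}\label{E:small}
|I|\,\Gamma^{2p}\le c_0,\qquad\text{where }\Gamma=Me^{2\|u\|_{L^1(I)}},
\end{equation}
then the solution exists on $I$ and $\|\psi(t)\|_\cA\le4\Gamma$.
\end{lemma}

\begin{proof}
As long as this bound holds, Gronwall's inequality improves it to
$2\Gamma\exp(|I|(2M+|\kappa|(4\Gamma)^{2p}))\le3\Gamma$.
\end{proof}

The \emph{residual} of a function $\tilde\psi$ is
$r=(i\partial_t+\Delta)\tilde\psi-F(\tilde\psi)-uQ\tilde\psi$. For
$r\in L^1(I;L^2)$, let
$$
[r]=\sup_{t\in I}\Big\|\int_{t_0}^tU(-t')r(t')\dd t'\Big\|.
$$
Duhamel's formula and Gronwall's inequality give the following estimate.

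\begin{lemma}\label{L:stab}
Let $|Q|\le1$, let $\psi$ be a solution on $I$, and let
$|\psi|,|\tilde\psi|\le B$ with $B\ge1$. Then
$$
\sup_I\|\psi-\tilde\psi\|\le
\exp\big(CB^{2p}|I|+\|u\|_{L^1(I)}\big)
\big(\|\psi(t_0)-\tilde\psi(t_0)\|+[r]\big).
$$
\end{lemma}

\section{The control potential}\label{S:2}

\subsection{Construction}

For $j\ge1$, let $K_j=2^{j^3}$, $L_j=2^{j!}$,
$N_j=(L_j,L_j^2,\dots,L_j^d)$, and
$$
S_j=\Big\{n+\sum_{i<j}a_iN_i:\ n\in\Z^d,\ |n|_\infty\le K_j,\
a_i\in\Z,\ |a_i|\le(j!)^5\Big\}.
$$
These sets are symmetric and increasing. We write $mS_j$ for the sum of
$m$ copies of $S_j$, and $\Pi_j$ for the Fourier projection onto $S_j$.
Constants $C$ do not depend on the \emph{level} $j$, and $o(1)$ refers to
$j\to\infty$. Directly from the definitions,
\begin{equation}\label{E:scales}
\begin{gathered}
K_j^d\le|mS_j|\le m^{d+j}K_j^{d+o(1)}\quad\text{uniformly in }m\ge1,
\qquad \max_{n\in S_j}|n|=L_j^{o(1)},\\
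K_{j+1}=K_j^{1+o(1)},\qquad e^{Cj^2}=K_j^{o(1)},\qquad
K_j+L_{j-1}=L_j^{o(1)}.
\end{gathered}
\end{equation}
For $\iota=0,1$, let
$S_j^\iota=\{n\in2S_j:\lfloor n_1/2\rfloor\equiv\iota\bmod2\}$. Given signs
$\xi_{j,n}=\pm1$, set
$$
X_j^\iota=\varkappa_j\sum_{n\in S_j^\iota}\xi_{j,n}e_n,\qquad
\varkappa_j=2^{-(d+1)j^2}|2S_j|^{-1/2}=K_j^{-d/2-o(1)}.
$$
For $j\ge j_0$, we call $X_j^\iota$ and $\overline{X_j^\iota}$ the
\emph{leaves} of level $j$. A \emph{monomial} is an expression formed from
leaves and characters $e_n$ by finitely many products, translations, and
operators $U(t)$.

\begin{proposition}\label{P:signs}
One can choose $j_0$ and the signs so that
\begin{itemize}
\item[(i)] every monomial is bounded in modulus by $1$;
\item[(ii)] if $X$ is a product of at most $j$ leaves of level $j$, then
$|\hat X(n)|\le|2S_j|^{-1/2}$ for $n\ne0$.
\end{itemize}
\end{proposition}

The proof is in the Appendix. Let $\cA$ be the space of sums
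$\sum a_i\cM_i$, where the $\cM_i$ are monomials, normed by the infimum of
$\sum|a_i|$. Monomials are trigonometric polynomials, and their set is
stable under products, conjugation, and $U(t)$. By (i), $\cA$ is an
invariant algebra, and $\|f\|_\cA\le\|f\|_W$.

Choose real trigonometric polynomials $Z_j$ with spectrum in $S_j$ and
$\|Z_j\|_W\le1$, so that every real trigonometric polynomial in the unit
ball of $W$ with coefficients in $\mathbb Q+i\mathbb Q$ occurs infinitely
often. Let $D_j^\iota=X_j^\iota+i\sum_{n\in S_j^\iota}\lan n\ran^{-d-1}e_n$.
The twelve \emph{profiles} of level $j$ are
$$
1+\upsilon D_j^\iota\quad(\upsilon=\pm1,\pm i;\ \iota=0,1),\qquad
\cos x_1,\qquad\sin x_1,\qquad\cos x_1+\sin x_1,\qquad Z_j.
$$
We label them $R_{j,l}$, with $l\in\Lambda=\{1,3,\dots,3^{11}\}$, and call
the first eleven \emph{regular}. They have spectrum in $2S_j$ and are
uniformly bounded in $\cA$. The potential of Theorem~\ref{T:A} is
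\begin{equation}\label{E:Q}
Q=\sum_{j\ge j_0}Q^{(j)},\qquad
Q^{(j)}=\frac{2c_*}{j^2}\Real\sum_{l\in\Lambda}e_{lN_j}R_{j,l},
\end{equation}
where $c_*>0$ is so small that $\sum_j\|Q^{(j)}\|_\cA\le1$ and
$\|Q^{(j)}\|_W\le K_j^d$.

When a single level $j$ is involved, we assume that it is large and omit
the index. Put $w(n)=\varkappa+\lan n\ran^{-d-1}$. If
$|\hat f(n)|\le\lan n\ran^{-d-1}$ and $R$ is a product of $r\le j$ regular
profiles or their conjugates, then
\begin{equation}\label{E:flat}
|\widehat{Rf}(n)|\le C^rK^{o(1)}w(n),\qquad\text{and}\qquad
|\widehat{Rf}(n)|\le Cw(n)\quad\text{if }r=1.
\end{equation}
Indeed, the functions with coefficients $O(\lan n\ran^{-d-1})$ form an
algebra, and each factor of $R$ is such a function plus a multiple of a
leaf. It remains to expand $R$ and use Proposition~\ref{P:signs}.

A \emph{channel} is a pair $\nu=(l,n)\in\Lambda\times3jS$. It is regular if
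$R_l$ is regular. We set $w_\nu=w(n)$ and
$$
h_\nu^+=\overline{R_l}\,e_n,\qquad h_\nu^-=R_l\,e_{-n},\qquad
B_\nu f=\sum_\pm\lan f,h_\nu^\pm\ran h_\nu^\pm.
$$
Since the profiles are bounded,
\begin{equation}\label{E:bessel}
\Big\|\sum_{\nu,\pm}z_\nu^\pm h_\nu^\pm\Big\|\le C\|z\|_{\ell^2}.
\end{equation}
The operators $B_\nu$ will describe the second-order action of the control.
The next lemma shows that they give all directions at a plane wave. Let
$\alpha_\nu(f)=|\hat f(n)|$ if $n\ne0$ and $\alpha_\nu(f)=\|f\|$ if $n=0$.
Then $\sum_\nu\alpha_\nu(f)^2\le C\|f\|^2$.

\begin{lemma}\label{L:span}
Let $k=\pm(1,0,\dots,0)$. For $f$ with spectrum in $S$ and
$\hat f(k)\in\R$, there are real numbers $c_\nu(f)$, real-linear in $f$ and
zero unless $\nu$ is regular and $n\in S$, such that
$$
\sum_\nu c_\nu(f)B_\nu e_k=f,\qquad w_\nu|c_\nu(f)|\le C\alpha_\nu(f).
$$
\end{lemma}

\begin{proof}
We have $\lan e_k,h_\nu^+\ran=\hat R_l(n-k)$ and
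$\lan e_k,h_\nu^-\ran=\overline{\hat R_l(n+k)}$. Let
$n\in S\setminus\{\pm k\}$, and choose $\iota$ with $n-k\in S^\iota$. Then
$n+k\notin S^\iota$, so for $R_l=1+\upsilon D^\iota$,
$$
B_\nu e_k=\widehat{D^\iota}(n-k)\,(\upsilon+\overline{D^\iota})\,e_n.
$$
Subtracting the vectors for $\upsilon$ and $-\upsilon$, we get
$2\upsilon\widehat{D^\iota}(n-k)e_n$ for $\upsilon=1,i$. As
$|\widehat{D^\iota}(n-k)|\ge C^{-1}w(n)$, this produces $\hat f(n)e_n$ with
the required bound. The other three regular profiles, with $n=0$, give the
vectors $\cos x_1$, $\pm i\sin x_1$, and $(1\pm i)(\cos x_1+\sin x_1)$.
Their real span is $\R e_k+\C e_{-k}$.
\end{proof}

\subsection{Averaging}

Let $\omega_\nu=|lN+n|^2$, and let
$E_\nu^\pm=e^{-i\omega_\nu t}e_{\pm(lN+n)}$. These functions solve the free
equation. On an interval $I$ with $|I|\le1$, we consider controls and waves
of the form
\begin{equation}\label{E:u}
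u(t)=\frac{2j^2}{c_*}\Real\sum_\nu g_\nu(t)e^{-i\omega_\nu t},\qquad
\chi(t)=\sum_{\nu,\pm}z_\nu^\pm(t)E_\nu^\pm(t).
\end{equation}
A family of scalar functions is \emph{slow} if the sum of their $C^1$
norms is at most $L^{1/5}$. A function $f\in C^1(I;W)$ is slow if its norm
is at most $L^{1/5}$ and its spectrum lies in $\{|m|\le L^{1/5}\}$.

\begin{lemma}\label{L:aver}
Let $g$, $z$, and $f$ be slow. Then $[r]\le L^{-1/2}$ when $r$ is any of
$$
uQf-\sum_{\nu,\pm}g_\nu\lan f,h_\nu^\pm\ran E_\nu^\pm,\qquad
uQ\chi-\sum_{\nu,\pm}\bar g_\nu z_\nu^\pm h_\nu^\pm,\qquad
(f-\hat f(0))\chi,\qquad f\bar\chi.
$$
Moreover, $\|u\|_{L^2}^2\le Cj^4\sum_\nu\|g_\nu\|_{L^2}^2+L^{-1/2}$ and
$\|u\|_{C^1}\le L_{j+1}^{1/5}$.
\end{lemma}

\begin{proof}
Expand the products into terms $b(t)e^{-i\Omega t}e_m$. Integration by
parts in $[\,\cdot\,]$ gains the factor $||m|^2-\Omega|^{-1}$. For the
terms coming from $Q^{(i)}$ with $i>j$, this factor is at most $L_i^{-1}$,
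and their total contribution is at most
$L^{1/2}\sum_{i>j}K_i^dL_i^{-1}\le L^{-1}$. For the other terms, the sum of
all $|b|+|\dot b|$ is at most $L^{2/5+o(1)}$. It is therefore enough to
show that $||m|^2-\Omega|\ge L$, except for the terms subtracted in the
statement.

We have $m=\alpha N+O(L^{1/5})$ and $\Omega=\beta|N|^2+O(|N|L^{1/5})$ with
bounded integers $\alpha,\beta$. So we may assume that $\alpha^2=\beta$. We
also note that $N\cdot n$ is a nonzero multiple of $L$ when
$0<|n|_\infty<L$.

In $f\bar\chi$, we have $\beta<0$, and no term remains. In $uQf$ and
$f\chi$, the remaining terms have $\Omega=|lN+n|^2$ and $m=\pm(lN+n')$,
with $n'=O(L^{1/5})$. Then
$|m|^2-\Omega=2lN\cdot(n'-n)+O(L^{2/5})$, which is at least $L$ in modulus
unless $n'=n$. The terms with $n'=n$ are the subtracted ones.

In $uQ\chi$, we have $\Omega=\omega_\nu\pm\omega_{\nu'}$, where $\nu=(l,n)$
comes from $\chi$ and $\nu'=(l',n')$ from $u$. Thus $\beta=l^2\pm l'^2$.
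The number $l^2+l'^2\equiv2\bmod4$ is not a square. Neither is $l^2-l'^2$
for $l\ne l'$, because $9^a-1$ is not a square for $a\ge1$. Hence $l=l'$,
$\alpha=0$, and $|m|^2-\Omega=2lN\cdot(n'-n)+O(L^{2/5})$. Only $n'=n$
remains, and $\alpha=0$ selects the carrier $\mp lN$ of $Q^{(j)}$. This
gives $\bar g_\nu z_\nu^\pm h_\nu^\pm$.

The same computation shows that the $\omega_\nu$ are $L$-separated, so
integration by parts in the cross terms gives the $L^2$ bound. The $C^1$
bound follows from \eqref{E:scales}.
\end{proof}

Consider the pairs $v=(f,z)$, where $f$ has spectrum in $4jS$ and
$z=(z_\nu^\pm)$, with the norm $\|v\|^2=\|f\|^2+\|z\|_{\ell^2}^2$. For
complex numbers $\gamma=(\gamma_\nu)$, let
$$
H_\gamma(f,z)=\Big(\sum_{\nu,\pm}\bar\gamma_\nu z_\nu^\pm h_\nu^\pm,\
\big(\gamma_\nu\lan f,h_\nu^\pm\ran\big)_{\nu,\pm}\Big).
$$
This operator is self-adjoint, and $\|H_\gamma\|\le C\max|\gamma_\nu|$ by
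\eqref{E:bessel}. Fix a nonnegative $\beta\in C_c^\infty(0,1)$ of integral
one, and let $\tau=L^{-1/20}$. The \emph{pulse} $\gamma$ on $[t',t'+\tau]$
is the control \eqref{E:u} with
$g_\nu(t)=\gamma_\nu\tau^{-1}\beta((t-t')/\tau)$.

\begin{lemma}\label{L:pulse}
Fix $M\ge1$. Let $u$ consist of $m\le4$ consecutive pulses
$\gamma^1,\dots,\gamma^m$ on $[0,m\tau]$. Assume that
$|\gamma_\nu^i|\le M$, $\|u\|_{L^1}\le Mj^2$, and $\|\psi_0\|_\cA\le M$.
Put $(f,z)=e^{-iH_{\gamma^m}}\cdots e^{-iH_{\gamma^1}}(\Pi\psi_0,0)$. Then
the solution issued from $\psi_0$ exists on $[0,m\tau]$, and
$$
\|\psi(m\tau)-f\|\le\|z\|_{\ell^2}+K^{o(1)}\|(1-\Pi)\psi_0\|+L^{-1/30}.
$$
\end{lemma}

\begin{proof}
Condition \eqref{E:small} holds with $\Gamma=K^{o(1)}$. Let
$v(t)=(f(t),z(t))$ solve $i\dot v=H_{g(t)}v$, $v(0)=(\Pi\psi_0,0)$. Its
norm is constant, and it has $L^{o(1)}$ components. Hence $g,z,f$ are slow,
and $\tilde\psi=f+\chi$ is bounded by $L^{o(1)}$. By Lemma~\ref{L:aver},
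its residual satisfies
$$
[r]\le2L^{-1/2}+4\tau\sup\|\Delta f-F(\tilde\psi)\|\le\tau L^{o(1)}.
$$
We conclude by Lemma~\ref{L:stab}, in which the exponential factor is
$K^{o(1)}$.
\end{proof}

\subsection{Localization of the spectrum}

For $s>d/2$, let $\cY^s$ be the space with norm
$$
\|f\|_{(s)}=\|f\|+\sup_jK_j^s\|(1-\Pi_j)f\|.
$$
We have continuous embeddings $H^s\subset\cY^s\subset W$. The first holds
because $S_j$ contains the cube $|n|_\infty\le K_j$, and the second because
$\sum|S_{j+1}|^{1/2}K_j^{-s}<\infty$.

\begin{lemma}\label{L:loc}
Let $M\ge1+\|V\|_W+\|\psi(t_0)\|_W+\|\psi(t_0)\|_{(s)}$, and assume
\eqref{E:small}. If $j$ is large and $\|u\|_{C^1(I)}\le L_j^{1/5}$, then
$$
\sup_I\|(1-\Pi_j)\psi\|\le C\Gamma^{2p+2}K_{j-1}^{-s}.
$$
The constant and the lower bound on $j$ depend only on $d,s,V,p,\kappa$.
\end{lemma}

\begin{proof}
Let $J=j^4$ and $\Sigma=2S_{j-1}+\{0,\pm lN_{j-1}:l\in\Lambda\}$. For large
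$j$, the set $\Sigma$ contains the spectrum of
$Q^{<j}=\sum_{i<j}Q^{(i)}$, and $J\Sigma\subset S_j$. The equivalent norm
$$
\|f\|_*=\inf\Big\{\sum_{m=0}^J2^m\|f_m\|_\cA:\ f=\sum_{m=0}^Jf_m,\
f_m\text{ has spectrum in }m\Sigma\text{ for }m<J\Big\}
$$
also makes $\cA$ an invariant algebra. Let $\tilde\psi$ solve the equation
with $\psi(t_0),V,Q$ replaced by $\Pi_{j-1}\psi(t_0),\Pi_{j-1}V,Q^{<j}$.
Lemma~\ref{L:exist} gives $\|\tilde\psi\|_*\le4\Gamma$. Hence
$f=\Pi_j\tilde\psi$ satisfies $\|\tilde\psi-f\|\le4\Gamma2^{-J}$. The
equation and \eqref{E:scales} give
$\|uf\|_{C^1(I;W)}\le L_j^{1/2}\Gamma^{2p+1}$.

The residual of $\tilde\psi$ in the original equation is
$$
r=-(V-\Pi_{j-1}V)\tilde\psi-u(Q-Q^{<j})(\tilde\psi-f)
-\sum_{i\ge j}uQ^{(i)}f.
$$
The frequencies of $Q^{(i)}f$ have length at least $L_i/2$. Integrating by
parts in the last sum, we find
$$
[r]\le C\Gamma K_{j-1}^{-s}+4\Gamma^22^{-J}
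+CL_j^{1/2}\Gamma^{2p+1}\sum_{i\ge j}K_i^dL_i^{-2}
\le C\Gamma^{2p+1}K_{j-1}^{-s}.
$$
The initial states differ by at most $MK_{j-1}^{-s}$, and the exponential
factor in Lemma~\ref{L:stab} is at most $C\Gamma$. This bounds
$\|\psi-f\|$ as required.
\end{proof}

\section{Global approximate controllability}\label{S:3}

\begin{theorem}\label{T:approx}
Let $d/2<s'<s$, $\psi_0,\psi_1\in H^s\cap\bS$, and $\eta>0$. There are
$t\in(0,\eta)$ and a smooth control such that the solution issued from
$\psi_0$ exists in $\cA$ on $[0,t]$ and $\|\psi(t)-\psi_1\|_{(s')}<\eta$.
\end{theorem}

For a real function $Z\ne0$ and $\theta\in\R$, consider the unitary
operator
$$
J_{Z,\theta}f=f+(e^{i\theta}-1)\|Z\|^{-2}\lan f,Z\ran Z.
$$

\begin{lemma}\label{L:refl}
Let $Z\ne0$ occur infinitely often among the $Z_j$, let $d/2<s'<s$, and let
$\psi_0\in\cY^s$. Then $\psi_0$ can be steered arbitrarily close to
$J_{Z,\theta}\psi_0$ in $\cY^{s'}$, in arbitrarily small time.
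\end{lemma}

\begin{proof}
Take a large $j$ with $Z_j=Z$, and use only the channel $(l,0)$ of this
profile, for which $h^\pm=Z$. Let $v_1=(Z/\|Z\|,0)$, and let $v_2=(0,z)$
with $z^\pm=2^{-1/2}$ on this channel. If
$\sqrt2\|Z\|\gamma=\frac\pi2e^{i\alpha}$, then
$$
e^{-iH_\gamma}v_1=-ie^{i\alpha}v_2,\qquad
e^{-iH_\gamma}v_2=-ie^{-i\alpha}v_1,
$$
and $H_\gamma$ vanishes on $\{v_1,v_2\}^\perp$. So the two pulses with
$\alpha=\theta+\pi$ and $\alpha=0$ send $(f,0)$ to $(J_{Z,\theta}f,0)$.
Their $L^1$ norm is $O(j^2)$. By Lemma~\ref{L:pulse}, the difference
$y=\psi(2\tau)-J_{Z,\theta}\psi_0$ satisfies $\|y\|\le K_j^{-s+o(1)}$. For
$i>j$, Lemma~\ref{L:loc} gives
$\|(1-\Pi_i)y\|\le K_j^{o(1)}K_{i-1}^{-s}$. These two bounds and
\eqref{E:scales} imply $\|y\|_{(s')}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:approx}]
Let $f\in H^s\cap\bS$, and choose $\theta$ with
$e^{-2i\theta}\int f^2\in\R$. Then $f=e^{i\theta}(a+ib)$ with real
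orthogonal $a,b\in H^s$. The operators $J_{b,-\pi/2}$, $J_{a+b,-\theta}$,
and $J_{a+b-1,\pi}$ send $f$ successively to $e^{i\theta}(a+b)$, $a+b$,
and $1$. Here an operator with $Z=0$ is replaced by the identity $J_{1,0}$.
Since $J_{Z,\theta}^{-1}=J_{Z,-\theta}$, six such operators send $\psi_0$
to $\psi_1$.

The vector $J_{Z,\theta}f$ depends continuously on $Z\ne0$ and $f$ in
$H^s$, and does not change when $Z$ is rescaled. At the cost of a small
error in $H^s$, we may thus assume that each $Z$ is as in
Lemma~\ref{L:refl}. The six operators are then bounded on all the spaces
$\cY^r$. It remains to apply the lemma six times, with exponents decreasing
from $s$ to $s'$.
\end{proof}

\section{Exact controllability}\label{S:4}

\subsection{Local exact controllability}

Let $k=\pm(1,0,\dots,0)$, and let $\phi$ be the uncontrolled solution with
$\phi(0)=e_k$. It is smooth on $[-T_0,0]\times\T^d$ for small $T_0>0$.

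\begin{theorem}\label{T:local}
Let $s>d/2$, and let $T_0$ be sufficiently small. For any $T\in(0,T_0]$,
there is $\eta>0$ with the following property. If $T'\in[T/2,T]$,
$\psi_0\in\bS$, and $\|\psi_0-\phi(-T')\|_{(s)}\le\eta$, then some
$u\in L^1$ steers $\psi_0$ to $e_k$ in time $T'$, with a solution
continuous in $\cA$. If $s>d$, one can take $u\in L^2$.
\end{theorem}

Let $s_0=d$ if $s>d$, and $s_0=d/2$ otherwise. Fix $\sigma$ and $\e>0$ with
$s_0+4\e<\sigma<s-\e$, and put
$$
\delta_j=K_j^{-\sigma},\qquad\lambda_j=K_j^{-\e},\qquad
t_j=-\lambda_j,\qquad I_j=[t_j,t_{j+1}].
$$
The theorem is obtained by iterating the following result.

\begin{proposition}\label{P:step}
Fix $M\ge1$, and let $j$ be large. Assume that $\psi(t_j)\in\bS$ and
\begin{equation}\label{E:ind}
\|\psi(t_j)\|_\cA\le M,\qquad\|\psi(t_j)-\phi(t_j)\|\le\delta_j,\qquad
\|(1-\Pi_j)\psi(t_j)\|\le\lambda_j\delta_j.
\end{equation}
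Then there is $u\in C_c^\infty(t_j,t_{j+1})$ such that
$$
\|\psi(t_{j+1})-\phi(t_{j+1})\|\le\delta_{j+1},\qquad
\|u\|_{C^1}\le L_{j+1}^{1/5},\qquad\|u\|_{L^1}\le\lambda_j^{1/2}.
$$
If $s>d$, then also $\|u\|_{L^2}\le\lambda_j$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:local}]
We work on $[-T',0]$ and take $\eta\le1$, so that $\psi_0$ is bounded in
$\cY^s$ by a fixed constant. We decrease $T_0$ so that \eqref{E:small}
holds whenever $\|u\|_{L^1}\le1$. For such controls, the solution exists on
$[-T',0]$ and is uniformly bounded in $\cA$.

Choose $j_1$ large, with $t_{j_1}>-T/2$ and
$\sum_{j\ge j_1}\lambda_j^{1/2}\le1$, and set $u=0$ before $t_{j_1}$. If
$\eta$ is small, Lemma~\ref{L:stab} gives the second inequality in
\eqref{E:ind} for $j=j_1$. We now apply Proposition~\ref{P:step} for
$j=j_1,j_1+1,\dots$. The third inequality in \eqref{E:ind} holds at each
step by Lemma~\ref{L:loc} on $[-T',t_j]$. Indeed, the control already
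constructed has $C^1$ norm at most $L_j^{1/5}$, and
$CK_{j-1}^{-s}\le\lambda_j\delta_j$. The resulting control has $L^1$ norm
at most one, and it belongs to $L^2$ if $s>d$. The solution is continuous
up to $t=0$, where it equals $\lim\phi(t_j)=e_k$.
\end{proof}

We turn to Proposition~\ref{P:step} and omit the index $j$. Since
$\psi(t_j),\phi(t_j)\in\bS$, their difference $y$ satisfies
$2\Real\lan y,\phi(t_j)\ran=-\|y\|^2$. As
$\|\phi(t_j)-e_k\|\le C\lambda$, we get
$|\Real\hat y(k)|\le C\lambda\delta$. By \eqref{E:ind} and the smoothness
of $\phi$, the function $a=\Pi y-(\Real\hat y(k))e_k$ therefore satisfies
\begin{equation}\label{E:a}
\|a\|\le\delta,\qquad\Real\hat a(k)=0,\qquad
\|\psi(t_j)-\phi(t_j)-a\|\le C\lambda\delta.
\end{equation}
We shall cancel $a$ up to an error $K^{o(1)}\lambda^{1/2}\delta$, which is
smaller than $\delta_{j+1}$. Only regular channels are used. The $C^1$
bound follows in both cases from Lemma~\ref{L:aver}.

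\subsection{Proof of Proposition~\ref{P:step} for $s\le d$}

Let $\varpi=|jS|^{-1}\mathbf1_{jS}*\mathbf1_{2jS}$. This function takes
values in $[0,1]$, equals $1$ on $jS$, and vanishes outside $3jS$. With the
notation of Lemma~\ref{L:span}, put
$$
\gamma_\nu=\lambda\varpi(n),\qquad
\gamma'_\nu=\frac{i}{2\lambda}c_\nu(-ia),\qquad
P=H_\gamma,\qquad H=H_{\gamma'}.
$$
Then
\begin{equation}\label{E:gamma}
\|(w_\nu\gamma'_\nu)\|_{\ell^2}\le C\delta/\lambda,\qquad
\|\gamma'\|_{\ell^2}\le\frac{C\delta}{\lambda\varkappa}\le\lambda^2,\qquad
\|P\|\le C\lambda,\qquad\|H\|\le C\lambda^2.
\end{equation}
Taking $t_j$ as the origin of time in \eqref{E:u}, we apply the pulses
$\gamma',\gamma,-\gamma',-\gamma$, followed by zero control.

\emph{Step 1. The cost.} By Lemma~\ref{L:aver} and the Cauchy--Schwarz
inequality, the pulses $\pm\gamma'$ have $L^1$ norm at most
$Cj^2\lambda^2$. For the pulses $\pm\gamma$, note that
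$\omega_\nu=l^2|N|^2+2lN\cdot n+|n|^2$ and $|n|^2t\le\tau L^{o(1)}$. Hence
$$
|u(t)|\le\frac{Cj^2\lambda}{\tau}
\Big(1+\sum_l\Big|\sum_n\varpi(n)e^{-2il(N\cdot n)t}\Big|\Big).
$$
The inner sum is $|jS|^{-1}$ times the product of two exponential sums,
over $jS$ and $2jS$. Each is $\pi/L$-periodic and has distinct frequencies.
By the Cauchy--Schwarz inequality and Parseval's identity, the mean modulus
of the inner sum over a period is at most
$(|2jS|/|jS|)^{1/2}=K^{o(1)}$. Since $\tau>\pi/L$, we obtain
$\|u\|_{L^1}\le K^{o(1)}\lambda\le\lambda^{1/2}$.

\emph{Step 2. An estimate on smooth vectors.} Let $v=(f,0)$, where $f$ has
spectrum in $S$ and $|\hat f(n)|\le C\lan n\ran^{-d-1}$. We claim that,
uniformly in $m\ge0$,
\begin{equation}\label{E:HP}
\|HP^mv\|\le K^{o(1)}\delta\,\lambda^{\min(m,2)-1}.
\end{equation}
For $m>j/4$, this follows from $\|P\|\le C\lambda$. For even $m\le j/4$,
only channels with $\varpi(n)=1$ contribute to $P^mv$, so
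$$
P^mv=(f_m,0),\qquad f_m=\Big(2\lambda^2\sum_l|R_l|^2\Big)^{m/2}f,\qquad
P^{m+1}v=\big(0,(\gamma_\nu\lan f_m,h_\nu^\pm\ran)\big).
$$
By \eqref{E:flat}, $|\lan f_m,h_\nu^\pm\ran|\le K^{o(1)}(C\lambda)^mw_\nu$.
Together with \eqref{E:gamma} and \eqref{E:bessel}, this proves
\eqref{E:HP} for $m$ and $m+1$.

\emph{Step 3. The commutator.} Let $H'=e^{iP}He^{-iP}$. The four pulses
correspond to the operator $\mathcal W=e^{iH'}e^{-iH}$. Expanding the
exponentials and using \eqref{E:gamma} and \eqref{E:HP}, we get
$$
H'v=Hv+i[P,H]v+O(K^{o(1)}\lambda\delta),\qquad
\mathcal Wv=v+i(H'-H)v+O(K^{o(1)}\lambda\delta).
$$
Take $v=(\Pi\phi(t_j),0)$. Step~2 also applies to
$\lambda^{-1}(v-(e_k,0))$, so, up to the same error, $[P,H]v$ equals
$$
[P,H](e_k,0)=\Big(\sum_\nu2i\Imag(\bar\gamma_\nu\gamma'_\nu)B_\nu e_k,\,0\Big)
=\Big(i\sum_\nu c_\nu(-ia)B_\nu e_k,\,0\Big)=(a,0).
$$
Thus $\mathcal Wv=v-(a,0)+O(K^{o(1)}\lambda\delta)$. Since
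$\|\mathcal W-1\|\le C\lambda^2$, it follows from \eqref{E:a} that
$\mathcal W(\Pi\psi(t_j),0)=v+O(K^{o(1)}\lambda\delta)$. By
Lemma~\ref{L:pulse}, $\|\psi-\phi\|\le K^{o(1)}\lambda\delta$ at time
$t_j+4\tau$. By Lemma~\ref{L:stab}, this distance grows at most by a
constant factor until $t_{j+1}$.\qed

\subsection{Proof of Proposition~\ref{P:step} for $s>d$}

Short pulses are too large in $L^2$, so the control now acts on all of
$I=I_j$, where $\lambda/2\le|I|\le\lambda$. Let $\mu(t)$ be the spatial
mean of the real function $A$ in \eqref{E:lin}, and let $\Phi$ be a
primitive of $\mu$. By \eqref{E:flat}, the functions
$b_\nu^\pm(t)=\lan\phi(t),h_\nu^\pm\ran$ satisfy
$|b_\nu^\pm|+|\dot b_\nu^\pm|\le Cw_\nu$ on $[-T_0,0]$.

\emph{Step 1. The control.} Let $a(t)$ be $U(t-t_j)a$ with the real part of
its $k$th coefficient removed. Then
$\|a(t)-U(t-t_j)a\|\le\lambda\delta$. Put $c_\nu(t)=c_\nu(-ia(t))$ and
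$\alpha_\nu=\alpha_\nu(a)$. By Lemma~\ref{L:span},
$$
w_\nu|c_\nu|\le C\alpha_\nu,\qquad
w_\nu|\dot c_\nu|\le L^{o(1)}\alpha_\nu,\qquad
\sum_\nu\alpha_\nu^2\le C\delta^2.
$$
We keep only the channels with $\alpha_\nu>0$, all of which have $n\in S$,
and use the control \eqref{E:u} with
$$
g_\nu=i\dot G_\nu,\qquad G_\nu=\rho_\nu\zeta_\nu e^{i\vartheta_\nu},\qquad
\rho_\nu^2=\frac{\lambda\alpha_\nu}{w_\nu},\qquad
\vartheta_\nu(t)=-\frac1{|I|\rho_\nu^2}\int_{t_j}^tc_\nu.
$$
The real cutoff $\zeta_\nu$ is chosen so that
\begin{equation}\label{E:orth}
\int_IG_\nu\,\partial_t(e^{i\Phi}b_\nu^\pm)\dd t=0.
\end{equation}
For this we use the Hobby--Rice theorem \cite{HR}: given $m$ integrable
real functions on an interval, some function with values $\pm1$ and at most
$m$ sign changes is orthogonal to all of them. Let
$I'=[t_j+2\lambda^2,t_{j+1}-2\lambda^2]$, and let $\zeta_\nu$ be the
convolution of $\varsigma\mathbf1_{I'}$ with
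$\lambda^{-2}\beta(\cdot/\lambda^2)$. Then \eqref{E:orth} consists of four
real orthogonality conditions on $\varsigma$, and we take $\varsigma$ from
the theorem. We have $|\zeta_\nu^{(m)}|\le C\lambda^{-2m}$ for $m\le2$, and
$\zeta_\nu$ is locally equal to $\pm1$ outside a set $\mathcal E_\nu$ of
measure at most $C\lambda^2$.

Since $|\dot\vartheta_\nu|\le C\lambda^{-2}$ and
$|\ddot\vartheta_\nu|\le L^{o(1)}$, the family $g$ is slow and
$|g_\nu|\le C\rho_\nu\lambda^{-2}$. By Lemma~\ref{L:aver},
$$
\|u\|_{L^2}^2\le Cj^4\lambda^{-2}\sum_\nu\frac{\alpha_\nu}{w_\nu}+L^{-1/2}
\le K^{d+o(1)}\lambda^{-2}\delta\le\lambda^2.
$$

\emph{Step 2. The high modes.} Define $z$ by
$i\dot z_\nu^\pm=\mu z_\nu^\pm+g_\nu b_\nu^\pm$ and $z(t_j)=0$. This family
is slow. Integration by parts gives
$$
z_\nu^\pm=G_\nu b_\nu^\pm
-e^{-i\Phi}\int_{t_j}^tG_\nu\,\partial_t(e^{i\Phi}b_\nu^\pm)
=G_\nu\lan e_k,h_\nu^\pm\ran+O(\lambda\rho_\nu w_\nu).
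$$
By \eqref{E:orth}, $z(t_{j+1})=0$. Moreover,
$\|z\|_{\ell^2}^2\le C\sum\alpha_\nu w_\nu\le C\delta$, so the wave $\chi$
in \eqref{E:u} satisfies $|\chi|\le C(|S|\delta)^{1/2}\le1$. Changing the
sign of $\zeta_\nu$ changes only the signs of $g_\nu$ and $z_\nu^\pm$. For
independent random signs, the expectation of $|\chi(t,x)|^4$ is at most
$C\delta^2$. We may therefore choose these signs so that
\begin{equation}\label{E:L4}
\int_I\|\chi\|_{L^4}^2\dd t\le C\lambda\delta.
\end{equation}
Outside $\mathcal E_\nu$, we have
$\bar g_\nu G_\nu=-\rho_\nu^2\dot\vartheta_\nu=c_\nu/|I|$. Hence the
function
$\bar g_\nu z_\nu^\pm-|I|^{-1}c_\nu\lan e_k,h_\nu^\pm\ran$ is
$O(\alpha_\nu)$ outside $\mathcal E_\nu$ and $O(\alpha_\nu/\lambda)$ on
$\mathcal E_\nu$. Its norm in $L^2(I)$ is thus $O(\alpha_\nu)$. Using
\eqref{E:bessel} and $\sum c_\nu B_\nu e_k=-ia(t)$, we obtain
\begin{equation}\label{E:force}
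\int_I\Big\|\sum_{\nu,\pm}\bar g_\nu z_\nu^\pm h_\nu^\pm
+\frac i{|I|}U(t-t_j)a\Big\|\dd t\le C\lambda^{1/2}\delta.
\end{equation}

\emph{Step 3. The approximate solution.} Let
$y(t)=|I|^{-1}(t_{j+1}-t)U(t-t_j)a$ and $\tilde\psi=\phi+y+\chi$. This
function is uniformly bounded. It equals $\phi+a$ at $t_j$ and $\phi$ at
$t_{j+1}$. Its residual is
\begin{align*}
r={}&\Big(\sum_{\nu,\pm}g_\nu b_\nu^\pm E_\nu^\pm-uQ\phi\Big)
+\big(\mu\chi-F'(\phi)\chi\big)
-\Big(\frac i{|I|}U(t-t_j)a+uQ\chi\Big)\\
&-\big(F(\tilde\psi)-F(\phi)-F'(\phi)\chi\big)-uQy.
\end{align*}
The smooth functions $\phi,A,A'$ differ from slow ones by $O(L^{-1})$ in
$W$. By Lemma~\ref{L:aver}, the first two terms contribute $O(L^{-1/2})$ to
$[r]$. By the same lemma and \eqref{E:force}, the third contributes
$O(\lambda^{1/2}\delta)$. The fourth is bounded pointwise by
$C(|y|+|\chi|^2)$ and contributes $O(\lambda\delta)$, by \eqref{E:L4}. The
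last contributes at most $\|u\|_{L^1}\delta\le\lambda\delta$. Now
Lemma~\ref{L:stab} and \eqref{E:a} give
$\|\psi(t_{j+1})-\phi(t_{j+1})\|\le C\lambda^{1/2}\delta$.\qed

\subsection{Proof of Theorem~\ref{T:A}}

Take $s'\in(d/2,s)$, with $s'>d$ if $s>d$. Suppose first that $T\le T_0$.
By Theorem~\ref{T:approx}, any state in $H^s\cap\bS$ can be brought
arbitrarily close to $\phi(-T)$ in $\cY^{s'}$, in an arbitrarily short time
$t$. It is then also close to $\phi(-T+t)$. Theorem~\ref{T:local}, with
exponent $s'$ and $T'=T-t$, steers it to $e_k$ in total time $T$. Since
$e_k\in H^s\cap\bS$, concatenation gives the same conclusion for every
$T>0$.

Finally, steer $\psi_0$ to $e_k$ and $\overline{\psi_1}$ to $e_{-k}$, each
in time $T/2$. The time reversal of the second solution joins $e_k$ to
$\psi_1$.\qed

\section{Exact controllability in $H^2$ on the circle}\label{S:5}

Let $d=1$, and let $Q$ be one of the two families in Theorem~\ref{T:B}. For
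the first, set $P_1=Q_c$, $P_2=Q_s(\cdot-\pi)$, $x_1=0$, and $x_2=\pi$. For
the second, set $P_1=P_c$, $P_2=P_s$, and $x_1=x_2=0$. In both cases,
\begin{itemize}
\item[(a)] the maps $h\mapsto P_a(h-h(x_a))$, $a=1,2$, are bounded on $H^2$;
\item[(b)] the $2\times2$ matrices $(n^2\hat P_a(\pm n))$, $n\ge2$, and
their inverses are uniformly bounded.
\end{itemize}
For real $H^1$ functions of zero mean, these properties with $x_a=0$ are
the definition of an admissible pair. For the first family, (a) is
\cite[Lemma~3.1]{N} and (b) is immediate. By
\cite[Lemma~3.3 and Proposition~4.3]{N} and translation invariance,
\begin{equation}\label{E:smooth}
\Big\|\int_r^tU(-t')(u\cdot Q)h\dd t'\Big\|_{H^2}
\le C_T\|u\|_{L^2(r,t)}\|h\|_{C([r,t];H^2)},\qquad0\le r\le t\le T.
\end{equation}
It follows that \eqref{E:nls} is locally well posed in $H^2$, and that the
solution depends smoothly on $(\psi_0,u)\in H^2\times L^2$. This is
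\cite[Proposition~3.4]{N}. Its proof uses only \eqref{E:smooth} and the
fact that $F$ is a polynomial map on $H^2$, so it applies for every $V$.

\subsection{The linearized equation}

Let $u_1^0,u_2^0$ be bounded increasing functions on $[0,1]$ whose sets of
jumps are dense and disjoint. Let $\phi$ now denote the solution with
$\phi(0)=1$ and control term $u^0\cdot Q=u_1^0\cos x+u_2^0\sin x$. For small
$T$, it does not vanish on $[0,T]\times\T$ and is Lipschitz in time with
values in every $H^m$. Adding $u^0\cdot Q$ to the function $A$ in
\eqref{E:lin}, we write the linearized equation as
\begin{equation}\label{E:linear}
i\partial_tv=-\partial_x^2v+Av+A'\bar v+(u\cdot Q)\phi,\qquad v(0)=0.
\end{equation}

\begin{proposition}\label{P:onto}
For small $T>0$, the operator $\mathcal L:u\mapsto v(T)$ maps
$L^2(0,T;\R^q)$ onto $\{v\in H^2:\Real\lan v,\phi(T)\ran=0\}$.
\end{proposition}

\begin{proof}
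\emph{Step 1. Lower-order terms.} Let $\mu(t)$ be the mean of $A$, let
$\Phi$ be a primitive of $\mu$, and put
$$
y(t)=-i\int_0^tU(-r)e^{i\Phi}(u\cdot Q)\phi\dd r,\qquad
v^0(t)=e^{-i\Phi(t)}U(t)y(t).
$$
We show that $u\mapsto v(T)-v^0(T)$ is compact. Gronwall's inequality
bounds the $H^2$ norm of this difference by
\begin{equation}\label{E:K}
C\sup_t\Big\|\int_0^t\mathcal K(r)y(r)\dd r\Big\|_{H^2},\qquad
\mathcal K(r)f=U(-r)\big((A-\mu)e^{-i\Phi}U(r)f
+A'e^{i\Phi}\overline{U(r)f}\big).
\end{equation}
The integral of $\mathcal K$ over any interval is compact on $H^2$. Indeed,
by approximation in $L^1(0,T;H^2)$, we may replace the two coefficients by
functions $\mathbf1_J(r)e_m$, where $J$ is an interval and $m\ne0$ for the
first coefficient. The resulting operators send $e_n$ to
$e_{m\pm n}\int_Je^{ir((m\pm n)^2\mp n^2)}\dd r$, and this integral tends
to zero as $|n|\to\infty$.

Now let $u\rightharpoonup0$ along a sequence, so that
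$y(t)\rightharpoonup0$ for every $t$. By \eqref{E:smooth},
$\|y(t)-y(r)\|_{H^2}\le C\|u\|_{L^2(r,t)}$. Divide $[0,T]$ into $N$ equal
intervals. Freezing $y$ on each of them and restricting $t$ to their
endpoints changes \eqref{E:K} by $O(N^{-1/2})$. For fixed $N$, the
remaining expression tends to zero by compactness. This proves the claim.

\emph{Step 2. The range is closed.} Let $\beta_a(t)=e^{i\Phi(t)}\phi(t,x_a)$,
and let $u_{(a)}$ be the control multiplying $P_a$. An operator
$u\mapsto\int_0^Tu(r)f(r)\dd r$ with $f\in C([0,T];H^2)$ is compact. By
(a), the Fourier coefficients of $iy(T)$ are therefore, modulo a compact
operator,
\begin{equation}\label{E:mom}
\sum_{a=1,2}\hat P_a(n)\int_0^Tu_{(a)}\beta_ae^{in^2t}\dd t.
\end{equation}
We claim that, for large $n_0$, the integrals with $a=1,2$ and $n\ge n_0$
can be prescribed arbitrarily in $\ell^2$.

For the first family, $u_{(1)}=u_{(2)}=u_3$. By the equation,
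$i\partial_t\log(\beta_1/\beta_2)$ equals $2u_1^0$ plus a continuous
function. Hence $\beta_1$ and $\beta_2$ are linearly independent. Choose
$\xi_a\in C_c^\infty(0,T)$ with $\int\xi_a\beta_b=\delta_{ab}$. For
$c\in\ell^2$, the function
$$
u_3=2\Real\sum_{a=1,2}\sum_{m\ge n_0}c_{a,m}\xi_ae^{-im^2t}
$$
belongs to $L^2$. Its moments are $c$ plus a real-linear error. As the
$\beta_a$ are Lipschitz, the squared Hilbert--Schmidt norm of the error is
at most
$$
C\sum_{\substack{m,n\ge n_0\\m\ne n}}(n^2-m^2)^{-2}
+C\sum_{m,n\ge n_0}(n^2+m^2)^{-2}=O(1/n_0).
$$
A Neumann series proves the claim. For the second family, the same argument
applies to each control separately, using only $\beta_a\ne0$.

By (b), the coefficients \eqref{E:mom} with $|n|\ge n_0$ can be those of any
$H^2$ function. With Step~1, this gives a bounded operator
$\mathcal R:H^2\to L^2$ such that $\mathcal L\mathcal R-1$ is compact. So
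the range of $\mathcal L$ contains a closed subspace of finite codimension,
and is closed.

\emph{Step 3. The annihilator of the range.} Let $\varphi_T\in H^{-2}$
satisfy $\Imag\lan\mathcal Lu,\varphi_T\ran=0$ for all $u$. Let
$\varphi\in C([0,T];H^{-2})$ solve the homogeneous equation in
\eqref{E:linear} with $\varphi(T)=\varphi_T$, and set
$$
\rho=\Real(\bar\phi\varphi),\qquad
J=\Imag(\bar\phi\,\partial_x\varphi+\bar\varphi\,\partial_x\phi).
$$
The equations for $\phi$ and $\varphi$ give
\begin{equation}\label{E:hydro}
\partial_t\rho+\partial_xJ=0,\qquad
\partial_tJ=2(u_1^0\sin x-u_2^0\cos x)\rho+Y,
\end{equation}
where $Y$ is continuous in time with values in distributions. Let $E$ be
the space of smooth functions $f$ such that $\int\rho(t)f=0$ for all $t$.
If only $u_1,u_2$ are nonzero, then
$\partial_t\Imag\lan v,\varphi\ran=-\int(u\cdot Q)\rho$. Thus
$\cos x,\sin x\in E$.

Let $f\in E$. By \eqref{E:hydro}, $\int Jf'=0$, and then
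$$
2u_1^0(t)\int\rho f'\sin x-2u_2^0(t)\int\rho f'\cos x+\int Yf'=0
\quad\text{for almost every }t.
$$
The three integrals are continuous in $t$. Comparing one-sided limits, we
see that the first vanishes at the jumps of $u_1^0$, and the second at
those of $u_2^0$. By density, $f'\sin x$ and $f'\cos x$ belong to $E$.
Hence $e_n\in E$ with $n\ne0$ implies $e_{n\pm1}\in E$, and so $\rho=0$.

It follows that $\varphi=i\theta\phi$ with a real distribution $\theta$. By
\eqref{E:hydro}, $J=|\phi|^2\partial_x\theta$ is independent of $x$. Since
$\partial_x\theta$ has zero mean, $J=0$. Thus $\varphi_T\in i\R\phi(T)$.
Conversely, this line annihilates the range, by conservation of mass. With
Step~2, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{T:B}}

By \cite[Theorem~A]{N}, the potentials $1,\cos x,\sin x$ give approximate
controllability in $H^2$ between any two states of $H^2\cap\bS$, at any
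time and for all $V,p,\kappa$. Let us check that the potential $1$ can be
omitted. Omitting it changes the final state only by a constant phase.
Write $\psi(t;f,u)$ for the solution with initial state $f$ and a control
$u$ acting through $\cos x$ and $\sin x$. By \cite[Proposition~1.2]{DN}, for
$f\in H^2$, smooth real $\theta$, and constant $u$,
$$
e^{-i\theta/\sqrt t}\,\psi\big(t;e^{i\theta/\sqrt t}f,u/t\big)
\longrightarrow e^{-i((\theta')^2+u\cdot Q)}f
\quad\text{in }H^2\text{ as }t\to0^+.
$$
We use this first with $\theta=0$, and then with $u=0$ and
$\theta=\sqrt c\cos x$, $\sqrt c\sin x$. It shows that $f$ can be steered
arbitrarily close to $e^{-ic}f$, for any $c\ge0$, in arbitrarily small time.
So we approach the target up to a phase at time $T-\eta$, correct the phase
in time less than $\eta$, and finish with zero control. The last piece
creates an error that tends to zero with $\eta$.

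Now fix a small $\tau<T$. By Proposition~\ref{P:onto} and the implicit
function theorem on the manifold $H^2\cap\bS$, there are neighborhoods
$\mathcal O_0$ of $1$ and $\mathcal O_1$ of $\phi(\tau)$ such that every
state in $\mathcal O_0$ can be steered to every state in $\mathcal O_1$ in
time $\tau$. In time $(T-\tau)/2$, we steer $\psi_0$ into $\mathcal O_0$,
and $\overline{\psi_1}$ to a state whose conjugate lies in $\mathcal O_1$.
Reversing the second solution and joining the two pieces completes the
proof.\qed

\section*{Appendix. Choice of the signs}
\addcontentsline{toc}{section}{Appendix. Choice of the signs}

We prove Proposition~\ref{P:signs}. Let $\theta_j=e^{-1/j}$, and let $j_0$
be large. We choose the signs level by level so that (ii) holds together
with the following property, which implies (i):
\begin{itemize}
\item[$(\mathrm C_j)$] a monomial with $m$ leaves, all of level at most
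$j$, is bounded by $\theta_j^m$.
\end{itemize}
Leaves are counted with multiplicity. Property $(\mathrm C_{j_0-1})$ is
trivial. Assume $(\mathrm C_{j-1})$, and take the signs of level $j$
independent and uniformly distributed. We say that a monomial has type
$(r,m)$ if it has $r$ leaves of level $j$, $m$ leaves of lower levels, and
no others. A monomial is linear in each of its subexpressions.

\emph{Step 1. Moments.} Let $\cM$ have type $(r,m)$, with $1\le r\le2j$.
Expand the leaves of level $j$ in Fourier series. By $(\mathrm C_{j-1})$,
$$
\cM(x)=\sum_{n_1,\dots,n_r\in2S}a_{n_1\dots n_r}(x)\,\xi_{n_1}\cdots\xi_{n_r},
\qquad|a_{n_1\dots n_r}|\le\theta_{j-1}^m\varkappa^r.
$$
A product of $2r$ signs has zero expectation unless its indices can be
split into equal pairs. There are at most $(2r)^r$ pairings, so
$$
\mathbb E|\cM(x)|^2\le\theta_{j-1}^{2m}(2r\varkappa^2|2S|)^r.
$$
If $X$ is a product of $r$ leaves of level $j$ and $n\ne0$, the sum for
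$\hat X(n)$ carries a constraint $\pm n_1\pm\dots\pm n_r=n$. For each
pairing, this constraint is either impossible or determines one of the $r$
free indices. Hence
$$
\mathbb E|\hat X(n)|^2\le|2S|^{-1}(2r\varkappa^2|2S|)^r.
$$
Bonami's inequality \cite{Bo} states that
$\|Y\|_{L^q}\le q^{r/2}\|Y\|_{L^2}$ for $q\ge2$ and any polynomial $Y$ of
degree at most $r$ in independent signs. We take $q=2^{j^2}$ and recall
that $\varkappa^2|2S|=2^{-2(d+1)j^2}$. By Markov's inequality, each of the
bounds
\begin{equation}\tag{A.1}\label{E:prob}
|\cM(x)|\le\tfrac12\theta_{j-1}^m2^{-dj^2r},\qquad
|\hat X(n)|\le|2S|^{-1/2}
\end{equation}
fails with probability at most $2^{-q}$.

\emph{Step 2. A union bound.} Suppose also that $m\le j^7$. The identity
$$
U(t)(e_nf)=e^{-it|n|^2}e_n\,(U(t)f)(\cdot-2tn)
$$
allows us to factor all characters out of $\cM$. Thus $|\cM(x)|$ is the
modulus at the origin of a monomial with the same leaves and no characters,
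in which one translation and one operator $U(t)$ are applied to each leaf
and each product. There are at most $e^{j^8}$ forms of such expressions.
Each depends on at most $Cj^7$ parameters in $[0,2\pi]$, with Lipschitz
constant at most $L$, by \eqref{E:scales}. Grids of mesh $L^{-2}$ for all
these forms contain at most $2^{Cj^7j!}$ points. There are even fewer pairs
$(X,n)$ with $n\in2jS$, and $j^7j!=o(q)$.

We can therefore fix signs for which \eqref{E:prob} holds in all these
cases. This gives (ii). Since $L^{-1}$ is smaller than the first bound in
\eqref{E:prob}, it also gives
\begin{equation}\tag{A.2}\label{E:sup}
\|\cM\|_{L^\infty}\le\theta_{j-1}^m2^{-dj^2r}\le\theta_j^{m+r},
\qquad1\le r\le2j,\quad m\le j^7.
\end{equation}

\emph{Step 3. Larger monomials.} The spectrum of a monomial of type $(r,m)$
lies in a translate of $2(m+r)S$. By \eqref{E:scales},
$$
\|\cM\|_W\le(m+r)^jK^{2d/3}\|\cM\|_{L^\infty}.
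$$
If $j\le r\le2j$ and $m\le j^7$, then $2^{-dj^2r}\le K^{-d}$, and
\eqref{E:sup} gives
\begin{equation}\tag{A.3}\label{E:W}
\|\cM\|_W\le\theta_j^{m+r}.
\end{equation}
This also holds if $1\le r\le2j$ and $m>j^7$. Indeed, the expansion in
Step~1 gives $\|\cM\|_{L^\infty}\le\theta_{j-1}^me^{Cj^4}$, while
$(\theta_j/\theta_{j-1})^m\ge e^{m/j^2}$.

We have proved $(\mathrm C_j)$ for $r\le2j$, and \eqref{E:W} for
$j\le r\le2j$ and all $m$. If $r>2j$, take a minimal subexpression of $\cM$
with at least $j$ leaves of level $j$. It has at most $2j$ such leaves, so
it satisfies \eqref{E:W}. Expanding it in Fourier series writes $\cM$ as a
combination of monomials in which this subexpression is replaced by a
character. Induction on $r$ now gives $(\mathrm C_j)$.\qed

\end{document}
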